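\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\para}{\par\medskip\refstepcounter{thm}\noindent\textbf{\thethm.}\ }

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\kk}{\Bbbk}
\newcommand{\C}{\mathcal{C}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Y}{\mathbb{Y}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\ren}{\mathrm{ren}}
\newcommand{\hd}{\mathbin{\nabla}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[Decomposition numbers and mutations of quivers]
{Decomposition numbers of Ariki-Koike algebras and mutations of quivers}
\author{Claude}
\date{Autonomous unpublished manuscript}

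\begin{abstract}
The graded decomposition matrix of an Ariki-Koike algebra in characteristic $p$
is the product of a known matrix and an adjustment matrix. We show that the
entries of the adjustment matrix are local invariants of a quiver. Let $\C_w$
be the monoidal categorification of a quantum unipotent group by a symmetric
quiver Hecke algebra over any field. We prove that each coefficient in the
Laurent expansion of a simple module of $\C_w$, in any seed, is determined by
$p$, the full subquiver which supports that term, and the restriction of the
$g$-vector to this subquiver. The Lie type, the element $w$ and the rest of
the seed play no role. Thus the dual $p$-canonical basis is an invariant of the
cluster structure. We deduce a reduction theorem and a product formula for
adjustment numbers, their invariance under cluster automorphisms, and a
criterion for their triviality.
\end{abstract}

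\maketitle
\addtocounter{section}{-1}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

Let $\mathscr H$ be the Ariki-Koike algebra of $G(r,1,n)$ over a field of
characteristic $p\ge0$, with parameters $q,Q_1,\dots,Q_r$. We assume that
$q^2\neq1$ and that every $Q_i$ is a power of $q^2$, which by \cite{DM} is the
essential case. Sawada \cite{Saw} approached the decomposition numbers of the
associated cyclotomic $q$-Schur algebra by a reduction. He showed that some of
them are shared with a smaller algebra, and obtained a product formula in this
way. For $p=0$ all the decomposition numbers are now known, by \cite{A} for
$\mathscr H$ and by \cite{RSVV,L} for the Schur algebra.

For $p>0$, Brundan and Kleshchev \cite{BK1,BK2} proved that the graded
decomposition matrix of $\mathscr H$ is the one for characteristic $0$
multiplied by an \emph{adjustment matrix}. Its entries $a(S,T)$ describe how a
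simple module $S$ of a quiver Hecke algebra in characteristic $0$ breaks into
simple modules $T$ modulo $p$. The same holds for symmetric groups. These
numbers can be expressed through $p$-Kazhdan-Lusztig polynomials \cite{EL}, and
they are non-trivial far more often than was expected \cite{W1,W2}. The
reduction theorems which followed Sawada's, such as \cite{ShW,BS}, each rest on
a particular operation on multipartitions.

We prove a reduction theorem of a different kind, which applies to all
symmetric quiver Hecke algebras at once. For an element $w$ of the Weyl group,
Kang, Kashiwara, Kim and Oh \cite{KKKO2} showed that a certain category $\C_w$
of modules categorifies a quantum cluster algebra. Every adjustment number of
$\mathscr H$ occurs in some $\C_w$. In each seed of the cluster algebra, a
simple module $S$ has a Laurent expansion
\[
[S]=\sum_{\bn}c_{\bn}(S)\,x^{g(S)-y(\bn)},
\]
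where $\bn$ runs over the dimension vectors of the quiver $B$ of the seed, and
$y$ is the linear map given by the exchange matrix. Let $J$ be the support of
$\bn$, and $B_J$ the full subquiver on $J$. Our main results (Theorems
\ref{main} and \ref{reduction}) are the following.

\par\medskip\noindent
(A) \quad \emph{The coefficient $c_{\bn}(S)$ depends only on $p$, $B_J$, $\bn$
and $g(S)|_J$.}
\par\medskip\noindent
(B) \quad \emph{If $g(S)-g(T)=y(\bn)$, then $a(S,T)$ depends only on the same
data.}
\par\medskip

The seed is arbitrary, and the two algebras being compared may belong to
different Lie types. In particular, two categories $\C_w$ with mutation
equivalent quivers have the same simple classes, up to frozen variables, in
every characteristic. When $B_J$ is disconnected we obtain a product formula.
We also show that, for any one prime $p$, the adjustment numbers attached to a
quiver are all trivial exactly when the quiver has finite cluster type.

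For $p=0$, statement (A) belongs to Qin's theory of common triangular bases
and freezing operators \cite{Q1,Q2,Q3}; see also \cite{KK}. That theory
characterizes the simple classes by bar-invariance and a condition on degrees.
No such characterization is known for $p>0$. As far as we know, the only simple
classes previously shown to be determined by the cluster structure for $p>0$
are the cluster monomials \cite{KKKO2,Mc}, and these do not depend on $p$. Our
results compare adjustment numbers and do not evaluate them in general. They
concern the simple modules of $\mathscr H$, hence only those columns for the
cyclotomic $q$-Schur algebra which survive the Schur functor.

The paper is arranged as follows. Section 1 collects the results that we quote,
and Section 2 relates Laurent expansions to $R$-matrices. Section 3 introduces
the main tool. The products of several deformed simple modules, taken in all
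possible orders, are lattices in a single space, and we regard this
configuration of lattices as a refinement of the Laurent expansion. We compute
it for the cluster variables of a seed and their first mutations. In Section 4
we show that the configurations for a head, and for a factor of a simple
product, can be recovered from known ones by linear algebra alone. This carries
the computation through any sequence of mutations and proves (A). Section 5
treats decomposition numbers.

\section*{Table of contents}

0. Introduction\par
1. Preliminaries on quiver Hecke algebras and cluster algebras\par
2. The Laurent expansion of a simple module\par
3. The configuration of a sequence of simple modules\par
4. A relationship between $\C_w$ and $\C_{\wt w}$\par
5. A reduction theorem for decomposition numbers

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries on quiver Hecke algebras and cluster algebras}

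\para
Let $\Gamma$ be a finite graph without loops, with $m_{ij}$ edges between the
vertices $i$ and $j$. Its root lattice carries the form given by
$(\alpha_i,\alpha_i)=2$ and $(\alpha_i,\alpha_j)=-m_{ij}$. Let $R(\beta)$ be
the symmetric quiver Hecke algebra of $\Gamma$ over a field $\kk$
\cite{KL,R}. It has generators $e(\nu),\xi_a,\tau_a$, and
$\tau_a^2e(\nu)=\pm(\xi_a-\xi_{a+1})^{m_{ij}}e(\nu)$ when
$\nu_a=i\ne j=\nu_{a+1}$.

Modules are graded by $\frac12\Z$, and $v$ is the shift of degree.
Homomorphisms of modules are homogeneous, of any degree. Simple modules are
absolutely simple, and we always grade them so that they are self-dual. For an
$R(\beta)$-module $M$ and an $R(\gamma)$-module $N$ we put
$M\star N=v^{(\beta,\gamma)/2}M\circ N$, where $\circ$ is the convolution
product. The unit object is $\one$. Duality reverses the product $\star$. It
induces on the Grothendieck ring an anti-automorphism with $v\mapsto v^{-1}$,
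the bar involution.

By means of characters, the Grothendieck ring of finite dimensional modules is
independent of $\kk$. Fix a prime $p$. If $S$ is simple in characteristic $0$,
reduction of a lattice gives
\begin{equation}\label{adj}
[S]=\sum_T a(S,T)\,[T],\qquad a(S,T)\in\N[v,v^{-1}],
\end{equation}
where $T$ runs over the simple modules in characteristic $p$. The $a(S,T)$ are
the (graded) \emph{adjustment numbers}.

\para
Let $z$ be a variable of degree $2$. We write $M_z$ for $\kk[z]\otimes M$, with
$\xi_a$ acting as $\xi_a+z$. If several factors of a product carry the same
variable $z$, the product is formed over $\kk[z]$. Thus
$(M\star N)_z=M_z\star N_z$. A simple module $M$ is \emph{real} if $M\star M$
is simple. The following facts are in \cite[\S1]{KKK}, \cite{KKKO1} and
\cite[\S\S2--3]{KKKO2}.

\medskip
(R1) There are $\kk[z,z']$-linear homomorphisms
$R_{M,N}:M_z\star N_{z'}\to N_{z'}\star M_z$, natural in $M$ and $N$. They
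satisfy the Yang-Baxter equation, and
$R_{L\star M,N}=(R_{L,N}\star1)(1\star R_{M,N})$.

\medskip
(R2) Let $M,N$ be simple. Then $R_{N,M}R_{M,N}$ is a power of $z-z'$, up to
sign. Dividing $R_{M,N}$ by the highest possible power of $z-z'$ gives
$R^{\ren}_{M,N}$, whose degree is denoted by $\Lambda(M,N)$. At $z=z'$ it is
the scalar extension of a non-zero map $r_{M,N}:M\star N\to N\star M$. If $L$
and $M\star N$ are also simple, then
$\Lambda(L,M\star N)=\Lambda(L,M)+\Lambda(L,N)$, and likewise with $L$ on the
right.

\medskip
(R3) Let $M,N$ be simple, one of them real. Then $M\star N$ has a simple head,
which is the image of $r_{M,N}$. As a graded module this head is
$v^{-\Lambda(M,N)/2}\,M\hd N$, with $M\hd N$ self-dual. The real factor and
$M\hd N$ determine the other factor. The product $M\star N$ is simple if and
only if $r_{M,N}$ is bijective, and we then say that $M$ and $N$
\emph{commute}. A product of pairwise commuting simple modules, all but at most
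one of them real, is simple.

\medskip
For real $M$ we scale $R^{\ren}_{M,M}$ so that $r_{M,M}=1$. By (R2), the maps
$R^{\ren}_{M,M}$ for $(z,z')$ and for $(z',z)$ are then mutually inverse.

\para\label{seeds}
Let $w$ be an element of the Weyl group of $\Gamma$, and let $\C_w$ be the
monoidal Serre subcategory of finite dimensional modules attached to $w$ in
\cite{KKKO2}. Its Grothendieck ring is the quantum cluster algebra of
\cite{GLS2}, which does not depend on $\kk$. Over any field, every quantum
cluster monomial is the class of a real simple module (\cite{KKKO2}; for
positive characteristic see also \cite[Theorem 1.1]{Mc}).

Let $t$ be a seed, with index set $K$, exchangeable indices $K^{\ex}$ and
exchange matrix $(b_{ak})_{a\in K,\,k\in K^{\ex}}$. Its \emph{quiver} is the
skew-symmetric matrix $B=(b_{jk})_{j,k\in K^{\ex}}$. For $J\subset K^{\ex}$ we
write $B_J$ for the full subquiver on $J$. Let $y_k\in\Z^K$ be the $k$-th
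column of the exchange matrix, and put $y(\bn)=\sum_k n_ky_k$.

For $a\in\N^K$ let $X^a$ be the simple module whose class is the cluster
monomial $x^a$, and put $X_j=X^{e_j}$. The Grothendieck ring of $\C_w$ lies in
the quantum torus $\T=\bigoplus_{a\in\Z^K}\Z[v^{\pm1/2}]\,x^a$. Here each $x^a$
is bar-invariant, and
\begin{equation}\label{torus}
x^ax^b=v^{-\lambda(a,b)/2}x^{a+b},\qquad \lambda(y_k,a)=2a_k,
\end{equation}
where $\lambda$ is the skew-symmetric form with
$\lambda(a,b)=\Lambda(X^a,X^b)$ for $a,b\in\N^K$. In particular the $y_k$ are
linearly independent.

Let $M_j$ be the real simple module obtained by mutation at $j$. It commutes
with $X_a$ for $a\neq j$. Writing $[\ ]_+$ for the positive part, we have
\begin{equation}\label{Mj}
[M_j]=x^{h_j}+x^{h_j-y_j},\qquad h_j=-e_j+[y_j]_+,
\end{equation}
and there is an exact sequence
\begin{equation}\label{exch}
0\to X^{h_j-y_j+e_j}\to M_j\star X_j\to X^{h_j+e_j}\to0 .
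\end{equation}

\para\label{red}
The quiver of the initial seed of $\C_w$ has a reddening sequence, and so does
its opposite (\cite{GLS1}, \cite{SW}). This property is preserved by mutation
and by passing to a full subquiver \cite{Mu}. Hence for any seed $t$ and any
$J\subset K^{\ex}$, some sequence of mutations at indices in $J$ leads to a
seed containing cluster variables $I_j$ $(j\in J)$ whose $g$-vectors restrict
to $-e_j$ on $J$. The $g$-vector is meant in the sense of \cite{FZ2}, with
$x^{-y_k}$ in the role of $\hat y_k$.

\para\label{loc}
The next result is used only in Section 5. Let $w=s_{i_1}\cdots s_{i_l}$ be a
reduced expression, and call a word \emph{$w$-dominated} if it has the form
$i_1^{n_1}\cdots i_l^{n_l}$ with all $n_k\ge0$. Let $\C_w^{\mathrm{loc}}$ be
the category obtained from $\C_w$ by inverting the frozen variables. Its simple
objects are those of $\C_w$ multiplied by Laurent monomials in the frozen
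variables. By \cite{KKOP1,KKOP2}, the functor $\C_w\to\C_w^{\mathrm{loc}}$
extends to an exact monoidal functor $\mathcal Q_w$ on all finite dimensional
modules. It sends each simple module to a simple object or to zero, and is
injective on the simple modules that it does not kill. On Grothendieck rings,
its kernel consists of the classes whose characters contain no $w$-dominated
word.

This kernel and the restriction to $\C_w$ determine the map on Grothendieck
rings, which is therefore independent of $\kk$ and commutes with the bar
involution. Hence $a(S,T)=a(\mathcal Q_wS,\mathcal Q_wT)$ whenever
$\mathcal Q_wS$ and $\mathcal Q_wT$ are non-zero.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Laurent expansion of a simple module}

\para
Fix a seed $t$ of $\C_w$. For a simple module $S$ choose a homogeneous
primitive idempotent $e_S$ with $e_SS\neq0$. We shift the grading of the exact
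functor $M\mapsto e_SM$ so that $e_SS$ lies in degree $0$. The graded dimension
of $e_SM$ is then the graded multiplicity of $S$ in $M$.

Let $M\in\C_w$. If all the coordinates of $a\in\N^K$ are large, every
composition factor of $M\star X^a$ has the form $X^c$. So the coefficient of
$x^b$ in $[M]$ is the graded dimension of
\[
\omega_b(M)=v^{\lambda(b,a)/2}\,e_{X^{a+b}}(M\star X^a).
\]
In particular it lies in $\N[v^{\pm1/2}]$. We use the exact functor $\omega_b$
with one $a$, large enough for the finitely many modules at hand.

\begin{lem}\label{det}
Let $M,N\in\C_w$ be simple. Suppose that the coefficient of $x^b$ in $[M][N]$
is $v^{-l/2}c$, where $c\neq0$ is bar-invariant. Then $\Lambda(M,N)\ge l$, with
equality if and only if $\omega_b(r_{M,N})$ is bijective.
\end{lem}

\begin{proof}
The coefficient of $x^b$ in $[N][M]$ is $v^{l/2}c$. Put $z'=0$ in
$R^{\ren}_{M,N}$ and apply $\omega_b$. By (R2) we obtain an injective map of
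degree $\Lambda(M,N)$ between free $\kk[z]$-modules of graded ranks $v^{-l/2}c$
and $v^{l/2}c$. Its determinant is a non-zero homogeneous polynomial of degree
$c(1)(\Lambda(M,N)-l)$. The map is bijective at $z=0$ exactly when this degree
is $0$.
\end{proof}

Part (i) of the next lemma is due to Kashiwara and Kim \cite{KK}, and part
(iii) is a categorical form of Qin's freezing operator \cite{Q3}. One short
argument proves all three parts.

\begin{lem}\label{gvec}
Let $S\in\C_w$ be simple, with $[S]=\sum_bc_bx^b$, and let $h\in\N^K$.

$({\rm i})$ There is a unique $g=g(S)$ such that $c_g\neq0$ and
$\lambda(b,e_a)\le\lambda(g,e_a)$ for all $a\in K$ and all $b$ with
$c_b\neq0$. We have $c_g=1$, and $g(S)$ determines $S$.

$({\rm ii})$ $g(S\hd X^h)=g(S)+h$.

$({\rm iii})$ For all large integers $N$,
\[
[S\hd X^{Nh}]=\sum_{\lambda(b,h)=\lambda(g,h)}c_b\,x^{b+Nh}.
\]
\end{lem}

\begin{proof}
Put $D(h)=\Lambda(S,X^h)$, which is additive in $h$ by (R2). Let $c_b\ne0$.
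By Lemma \ref{det} we have $\lambda(b,h)\le D(h)$. If equality holds, then
$x^{b+h}$ has coefficient $c_b$ in $[S\hd X^h]$, by Lemma \ref{det} and (R3).
Suppose that the inequality is strict. The coefficient of $x^{b+Nh}$ in
$[S\hd X^{Nh}]$ is bar-invariant, and by (R3) it is bounded term by term by
$v^{N(D(h)-\lambda(b,h))/2}c_b$. Hence it vanishes for large $N$. It follows
that $D(h)$ is the maximum of $\lambda(b,h)$, and that for large $N$ the class
$[S\hd X^{Nh}]$ consists of the terms where this maximum is attained.

Take $h=(1,\dots,1)$. For large $N$ the module $S\hd X^{Nh}$ is a cluster
monomial of $t$. So the maximum is attained at a single $g$, with $c_g=1$, and
$g$ determines $S$ by (R3). Additivity of $D$ gives $\lambda(g,e_a)=D(e_a)$ for
all $a$. This proves (i) and (iii). Finally, for any $h$, the exponent $g+h$
occurs in $[S\hd X^h]$, and all the exponents which occur have the form $b+h$
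with $c_b\neq0$. This proves (ii).
\end{proof}

The same proof, with the factors in the opposite order, gives an exponent
$g^-(S)$ which minimizes every $\lambda(\,\cdot\,,e_a)$. It determines $S$, and
$g^-(X^h\hd S)=g^-(S)+h$.

\para\label{Jmod}
By \cite{KK}, all the exponents in $[S]$ lie in $g(S)-y(\N^{K^{\ex}})$. From
now on we write
\begin{equation}\label{expansion}
[S]=\sum_{\bn\in\N^{K^{\ex}}}c_{\bn}(S)\,x^{g(S)-y(\bn)},\qquad c_0(S)=1.
\end{equation}
For a cluster monomial, $g(S)$ is the usual $g$-vector.

Let $J\subset K^{\ex}$. We call a simple module $S$ a \emph{$J$-module} if
$c_{\bn}(S)=0$ for all $\bn\notin\N^J$. By \eqref{torus} and Lemma \ref{det},
this means that $S$ commutes with every $X_a$, $a\notin J$. So the notion is
unchanged by mutations at indices in $J$. Multiplying a $J$-module by such an
$X_a$ changes neither $g|_J$ nor the $c_{\bn}$.

The modules $X_j$ and $M_j$ $(j\in J)$ will be called \emph{elementary}. We
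give a \emph{level} to each exponent in the class of an elementary module:
$h_j$ has level $0$, $e_j$ has level $1$, and $h_j-y_j$ has level $2$.

\begin{lem}\label{levels}
Let $Y,Y'$ be different elementary modules, and let $b,b'$ be exponents
occurring in $[Y],[Y']$. Then $\Lambda(Y,Y')-\lambda(b,b')$ is determined by
$B_J$, the indices of $Y,Y'$ and the levels of $b,b'$. It is $0$ if the level
of $b$ is smaller than that of $b'$.
\end{lem}

\begin{proof}
The sums $b+b'$ are distinct, so each $\omega_{b+b'}(Y\star Y')$ has dimension
one. Since $r_{Y,Y'}\neq0$, Lemma \ref{det} shows that $\Lambda(Y,Y')$ is the
maximum of the numbers $\lambda(b,b')$. For $j\ne l$ and
$\epsilon,\epsilon'\in\{0,1\}$, \eqref{torus} gives
\[
\lambda(h_j-\epsilon y_j,\,h_l-\epsilon'y_l)-\lambda(h_j,h_l)=
\begin{cases}
-2\epsilon(1-\epsilon')\,b_{jl}&\text{if }b_{jl}\ge0,\\
2(1-\epsilon)\epsilon'\,|b_{jl}|&\text{if }b_{jl}\le0.
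\end{cases}
\]
In both cases the maximum is attained at $(\epsilon,\epsilon')=(0,1)$. The
remaining cases follow from
$\lambda(h_j-\epsilon y_j,e_l)=\lambda(h_j,e_l)-2\epsilon\delta_{jl}$ and
skew-symmetry.
\end{proof}

The next lemma expresses a second mutation through first mutations. It is a
categorical version of the rank two computation in \cite{BFZ}.

\begin{lem}\label{second}
Let $j\neq k$ be in $J$, and put $m=|b_{kj}|$. Let $N$ be the new cluster
variable of $\mu_j\mu_k(t)$. There are $a,b\in\N^K$, vanishing at $j$ and $k$,
such that
\[
N\star X^b\simeq
\begin{cases}
(M_j\hd M_k^{\star m})\hd X^a&\text{if }b_{kj}\le0,\\
X^a\hd(M_k^{\star m}\hd M_j)&\text{if }b_{kj}>0,
\end{cases}
\]
and such that $a|_J$ and $b|_J$ depend only on $B_J$, $j$ and $k$.
\end{lem}

\begin{proof}
We work in the seed $t'=\mu_k(t)$, and mark its data by a prime. Its $k$-th
variable is $M_k$. Assume that $b_{kj}\le0$. Then $x^{h_j}$ does not involve
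$x_k$, so it is also a Laurent monomial of $t'$. The term $x^{h_j-y_j}$ is a
Laurent polynomial in $t'$. From its commutation relation with $x_j$, all its
exponents $c$ satisfy $\lambda'(c,e_j)=\lambda'(h_j,e_j)-2$. Hence
$g'(M_j)=h_j$, and Lemma \ref{gvec} (ii) gives
$g'(M_j\hd M_k^{\star m})=h_j+me_k$.

On the other hand $g'(N)=-e_j+[y'_j]_+$, and $b'_{kj}=m$. So
$h_j+me_k-g'(N)$ vanishes at $j$ and $k$, and its restriction to $J$ depends
only on $B_J$, $j$ and $k$. Let $b$ and $a$ be its positive and negative parts.
The two simple modules in the statement have the same vector $g'$, so they are
isomorphic. For $b_{kj}>0$ we argue in the same way with $x^{h_j-y_j}$ and
$g^-$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The configuration of a sequence of simple modules}

Let $P=\kk[z_1,\dots,z_d]$, with $\deg z_a=2$, and put
$\Delta=\prod_{a<b}(z_a-z_b)$.

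\begin{defi}
A \emph{configuration} is a graded $P[\Delta^{-1}]$-module $V$ together with
graded free $P$-submodules $V_\sigma$ of finite rank, one for each ordering
$\sigma$ of $\{1,\dots,d\}$, such that $V_\sigma[\Delta^{-1}]=V$. A morphism is
a linear map of degree $0$ which respects every $V_\sigma$.
\end{defi}

The spaces of morphisms are finite dimensional and idempotents split, so the
Krull-Schmidt theorem holds. The split Grothendieck group $\K_d$ of
configurations is therefore free over $\Z[v^{\pm1/2}]$, with a basis given by
the indecomposable configurations up to shift.

\para\label{VY}
Let $Y_1,\dots,Y_d\in\C_w$ be simple. For an ordering
$\sigma=(a_1,\dots,a_d)$ put
\[
V_\sigma=(Y_{a_1})_{z_{a_1}}\star\cdots\star(Y_{a_d})_{z_{a_d}} .
\]
For each $a<b$, let $\rho_{ab}$ be $R_{Y_a,Y_b}$ multiplied by a non-zero
scalar and an integral power of $z_a-z_b$, and put
$\rho_{ba}=\rho_{ab}^{-1}$. By (R1) and (R2), these maps identify all the
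modules $V_\sigma[\Delta^{-1}]$ consistently. We obtain a configuration
$V=V(Y_1,\dots,Y_d)$, graded as for the ordering $(1,\dots,d)$.

We call the choice of the $\rho_{ab}$ a \emph{normalization}. Changing
$\rho_{ab}$ multiplies those $V_\sigma$ in which $b$ precedes $a$ by a fixed
power of $z_a-z_b$. This operation is an auto-equivalence of the category of
configurations.

The quiver Hecke algebra acts on $V$ and preserves each $V_\sigma$. So $e_SV$
is a configuration for every simple module $S$. It is zero unless $S$ is a
composition factor of $Y_1\star\dots\star Y_d$, by Nakayama's lemma. We define
\begin{equation}\label{class}
\langle V\rangle=\sum_S[e_SV]\otimes[S]\ \in\ \K_d\otimes_{\Z[v^{\pm1/2}]}\T .
\end{equation}
As a configuration, $V$ is a direct sum of shifts of the $e_SV$, and each of
them occurs. Hence the basis elements of $\K_d$ which appear in
$\langle V\rangle$ are exactly the indecomposable summands of $V$, up to shift.

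For $X\in\C_w$ and $z\in\{z_1,\dots,z_d\}$, the modules $V_\sigma\star X_z$
form a configuration $V\star X_z$. We define $X_z\star V$ similarly, and use
\eqref{class} for these and their iterates as well.

\begin{lem}\label{pad}
We have $\langle V\star X_z\rangle=\langle V\rangle[X]$ and
$\langle X_z\star V\rangle=[X]\langle V\rangle$.
\end{lem}

\begin{proof}
Let $R(\beta)$ be the algebra acting on $V$, and put $A=R(\beta)[z]$. For a
simple module $T$ we have $e_T(V\star X_z)=E\otimes_AV$, where
$E=e_T(A\star X_z)$. By the basis theorem for quiver Hecke algebras,
$A\star X_z$ is a free right $A$-module of finite rank. So $E$ is a graded
projective module, that is, a direct sum of shifts of the modules $e_SA$.
Tensoring with $S$, on which $z$ acts as $0$, shows that the graded
multiplicity of $e_SA$ in $E$ equals that of $T$ in $S\star X$. This gives the
first formula, and the second is proved in the same way.
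\end{proof}

\begin{prop}\label{base}
Let $Y_1,\dots,Y_d$ be elementary modules, and put $g=\sum_ag(Y_a)$. For a
suitable normalization and some $s\in\frac12\Z$,
\[
\langle V(Y_1,\dots,Y_d)\rangle
=v^s\sum_{\bn\in\N^J}[E^{\bn}]\otimes x^{g-y(\bn)},
\]
where the configurations $E^{\bn}$ depend only on $\kk$, on $B_J$ and on the
sequence of symbols $X_j,M_j$.
\end{prop}

\begin{proof}
Fix a total order on the symbols, and take $\rho_{ab}=R^{\ren}_{Y_a,Y_b}$
whenever the symbol of $Y_a$ is at most that of $Y_b$. Inside $V$, any
renormalized $R$-matrix exchanging two neighbours $a,b$ is then, up to a
scalar, multiplication by $1$ or by
$(z_a-z_b)^{(\Lambda(Y_a,Y_b)+\Lambda(Y_b,Y_a))/2}$. This exponent is
determined by $B_J$ and the symbols, by Lemma \ref{levels}.

\emph{Step 1: a filtration.} Let $\Omega$ be the set of those $a$ for which
$Y_a=M_{j(a)}$ for some $j(a)$. Let $\Pi$ be the product of the modules
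$(X_{j(a)})_{z_a}$, $a\in\Omega$. We identify all the orders of its factors by
the isomorphisms $R^{\ren}$. Put $W=V\star\Pi$ and
$\pi=\sum_{a\in\Omega}e_{j(a)}$.

Fix an ordering $\sigma$, and let $a$ be the last element of $\Omega$ in it.
All the factors of $W_\sigma$ to the right of $Y_a$ are deformed monomials. So
we may move $(X_{j(a)})_{z_a}$ next to $Y_a$ and apply \eqref{exch}. In each of
the two resulting subquotients, we do the same with the preceding element of
$\Omega$, and so on. This gives a filtration of $W_\sigma$ with subquotients
$W_\sigma(A)$, where $A\subset\Omega$ is the set of places at which the
submodule in \eqref{exch} was chosen. The subquotient $W_\sigma(A)$ lies below
$W_\sigma(A')$ if the last place at which $A$ and $A'$ differ belongs to $A$.

Given $A$, let $t_a$ be the exponent of $[Y_a]$ of level $2$, $0$ or $1$,
according as $a\in A$, $a\in\Omega\setminus A$ or $a\notin\Omega$. Call
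$\sum_{a\in A}e_{j(a)}\in\N^J$ the \emph{content} of $A$. Each $W_\sigma(A)$ is
a product of modules $(Z_a)_{z_a}$, where the $Z_a$ are cluster monomials and
the family $(Z_a)$ determines $A$. If $A$ has content $\bn$, then
$W_\sigma(A)$ specializes at $z=0$ to $S=X^{g-y(\bn)+\pi}$.

Fix $\bn$, and put $E=v^{\lambda(g-y(\bn),\pi)/2}e_SW$. By Lemma \ref{pad},
$[E]$ is the coefficient of $x^{g-y(\bn)}$ in $\langle V\rangle$. The module
$E_\sigma$ has a filtration by free $P$-modules of rank one, one for each $A$
of content $\bn$. In the grading coming from $W_\sigma$, the generator for $A$
has degree
\begin{equation}\label{deg}
\delta_\sigma(A)=-\tfrac12\sum_{a\text{ precedes }b}\lambda(t_a,t_b).
\end{equation}

\emph{Step 2: the generic fibre.} Let $F$ be the field of fractions of $P$.
In $F\otimes W_\sigma(A)$, the outer tensor product of the $(Z_a)_{z_a}$ is a
simultaneous generalized eigenspace of the $\xi$'s, and it generates the
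module. Every other such eigenspace is carried to it by intertwiners, which are
invertible because the $z_a$ are distinct. Hence $F\otimes W_\sigma(A)$ is
simple and determines $A$. By (R2) it does not depend on $\sigma$. Thus
$F\otimes W$ is multiplicity free, with composition factors indexed by the sets
$A$.

Say that $\sigma$ is \emph{adapted} to $A$ if the levels of the $t_a$ weakly
increase along $\sigma$. In this case $A$ is the lowest set of its content. So
$F\otimes W$ has a submodule whose only composition factor of content $\bn$ is
$A$. Applying $e_S$ to it gives a line $\ell_A\subset F\otimes E$. The sum of
two such submodules has the same property, so $\ell_A$ depends only on $A$.
The sum of these submodules over all $A$ contains every composition factor of
content $\bn$. Therefore $F\otimes E=\bigoplus_A\ell_A$.

\emph{Step 3: generators of the lines.} If $\sigma$ is adapted to $A$, then
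$E_\sigma\cap\ell_A$ is the lowest step of the filtration. Let $u_{\sigma,A}$
be a generator of it, of degree $\delta_\sigma(A)$. Suppose that another
adapted ordering $\sigma'$ is obtained by changing the neighbours $(a,b)$ to
$(b,a)$. Then $R^{\ren}_{Y_a,Y_b}$ sends $u_{\sigma,A}$ to $fu_{\sigma',A}$.
Here $f$ divides a power of $z_a-z_b$ by (R2), and has degree
$\Lambda(Y_a,Y_b)-\lambda(t_a,t_b)$ by \eqref{deg}. This degree is $0$ if
$Y_a=Y_b$, and is given by Lemma \ref{levels} otherwise. So for fixed $A$ the
ratios of the vectors $u_{\sigma,A}$ are determined by $B_J$ and the symbols,
up to scalars in $\kk^\times$.

Let $G$ be the group of permutations of $\Omega$ which preserve $j(a)$.
Renaming the variables by $\theta\in G$ maps $W_\sigma$ to $W_{\theta\sigma}$,
compatibly with our identifications. So $G$ acts semilinearly on $E$, and
$\theta u_{\sigma,A}\in\kk^\times u_{\theta\sigma,\theta A}$. Let $a,b$ be
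neighbours in $\sigma$ with $Y_a=Y_b=M_j$. Since $r_{M_j,M_j}=1$ and
$r_{X_j,X_j}=1$, the transposition $(a\,b)$ preserves $E_\sigma$ and acts
trivially modulo $z_a-z_b$. Hence, as in \cite{KKK}, the operator
\[
\partial_{ab}=(z_a-z_b)^{-1}\bigl(1-(a\,b)\bigr)
\]
of degree $-2$ preserves $E_\sigma$.

The group $G$ is transitive on the sets of content $\bn$. Fix one such set
$A_0$, and an adapted ordering $\sigma_0$ in which the places with the same
symbol and level are consecutive. The stabilizer of $A_0$ is generated by
transpositions $(a\,b)$ of neighbours. Each of them multiplies
$u=u_{\sigma_0,A_0}$ by a scalar, and this scalar is $1$ because
$u\notin(z_a-z_b)E_{\sigma_0}$. Hence $F\otimes E$ has a basis $(u_A)$, with
$u_{\theta A_0}=\theta u$, which is permuted by $G$. Up to scalars, every
$u_{\sigma,A}$ is a multiple of $u_A$ determined by $B_J$ and the symbols.

\emph{Step 4: bases of the lattices.} Let $\sigma$ be any ordering, and let
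$A$ have content $\bn$. Sort $\sigma$ by level, keeping the order within each
level, to obtain an adapted ordering $\sigma_A$. We return from $\sigma_A$ to
$\sigma$ by steps $(a,b)\mapsto(b,a)$ on neighbours, in which $t_a$ has smaller
level than $t_b$. Starting from $u_{\sigma_A,A}$, we apply at each step
$R^{\ren}_{Y_a,Y_b}$ if $Y_a\ne Y_b$, and $\partial_{ab}$ if $Y_a=Y_b$. In the
second case the two orderings give the same lattice. Let
$f_{\sigma,A}\in E_\sigma$ be the result.

Each step has degree $\lambda(t_a,t_b)$. This is Lemma \ref{levels} in the
first case, and the equality $\lambda(h_j,h_j-y_j)=-2$ in the second. So
$f_{\sigma,A}$ has degree $\delta_\sigma(A)$, by \eqref{deg}.

Call $(a,b)$ an \emph{inversion} of a set $A'$, for a given ordering, if $a$
precedes $b$, $Y_a=Y_b$, $a\in A'$ and $b\notin A'$. A step of the first kind
preserves each line $\ell_{A'}$ and its number of inversions. A step of the
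second kind raises the number of inversions of $A$ by one. It sends
$\ell_{A'}$ into $\ell_{A'}+\ell_{(a\,b)A'}$, where $A'$ gains at most one
inversion, and $(a\,b)A'$ has as many inversions after the step as $A'$ had
before it. By induction, $f_{\sigma,A}$ has a non-zero component in $\ell_A$,
and its other components belong to sets with fewer inversions for $\sigma$.

Thus for fixed $\sigma$ the $f_{\sigma,A}$ are linearly independent. They span
a free submodule of $E_\sigma$ with the same graded rank as $E_\sigma$, so they
form a basis. Up to scalars, their coordinates in the basis $(u_A)$ depend only
on $B_J$ and the symbols. Finally, the grading of $E$ is fixed by the numbers
$\delta_\sigma(A)$ for $\sigma=(1,\dots,d)$. By \eqref{torus},
$\delta_\sigma(A)-\delta_\sigma(\emptyset)$ depends only on $B_J$, $A$ and the
symbols. The proposition follows, with $s=\delta_\sigma(\emptyset)$ and
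$E^{\bn}=v^{-s}E$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A relationship between $\C_w$ and $\C_{\wt w}$}

\para\label{setting}
Let $\wt\Gamma$ be a second graph, $\wt w$ an element of its Weyl group, and
$\wt t$ a seed of $\C_{\wt w}$, over the same field $\kk$. Everything attached
to $\wt t$ carries a tilde. We assume that $J$ is a common subset of $K^{\ex}$
and $\wt K^{\ex}$, and that
\[
B_J=\wt B_J .
\]

Let $\Y\subset\T$ be the span of the $x^{y(\bn)}$, $\bn\in\Z^J$. We have
$\lambda(y_j,y_k)=2b_{jk}$, so we may identify the ring $\Y$ with its
counterpart in $\wt\T$. For $\Phi\in\K_d\otimes\Y$ put
$\Phi^{(h)}=x^{-h}\Phi x^h$. By \eqref{torus}, this operation depends only on
$h|_J$.

For $Z\in\K_d\otimes\T$ and $\wt Z\in\K_d\otimes\wt\T$, we write
$Z\sim\wt Z$ if
\[
Z=x^g\Phi,\qquad \wt Z=v^s\,\wt x^{\,\wt g}\Phi,\qquad g|_J=\wt g|_J,
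\]
for some $\Phi\in\K_d\otimes\Y$, $s\in\frac12\Z$, $g$ and $\wt g$.

\begin{defi}
A \emph{pair} $(Y,\wt Y)$ consists of simple modules $Y\in\C_w$ and
$\wt Y\in\C_{\wt w}$. A sequence of pairs $(Y_a,\wt Y_a)_{1\le a\le d}$ is
\emph{matched} if, for suitable normalizations,
\[
\langle V(Y_1,\dots,Y_d)\rangle\sim\langle V(\wt Y_1,\dots,\wt Y_d)\rangle .
\]
A set of pairs is matched if every finite sequence of its elements, with
repetitions allowed, is matched.
\end{defi}

\para\label{remarks}
We often name a pair by its first member. Whether a sequence is matched does
not depend on its order. We shall use three further remarks.

(a) We have $\K_1=\Z[v^{\pm1/2}]$ and $\langle V(Y)\rangle=[Y]$. So if a
single pair $(Y,\wt Y)$ is matched, then $Y$ and $\wt Y$ are $J$-modules with
$g(Y)|_J=g(\wt Y)|_J$ and $c_{\bn}(Y)=c_{\bn}(\wt Y)$ for all $\bn\in\N^J$.

(b) For a matched sequence, we may prescribe the normalization of $V$ and then
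adjust that of $\wt V$. Once this is done, $V$ and $\wt V$ have the same
indecomposable summands, up to shift. Both statements follow from \ref{VY}.

(c) Let $\mathcal F$ be an additive functor with values in configurations,
which commutes with shifts and is defined on the sums of shifted summands of
$V$ and $\wt V$. Since $e_S$ acts by an endomorphism of $V$, we have
$e_S\mathcal F(V)=\mathcal F(e_SV)$. Hence
$\langle V\rangle\sim\langle\wt V\rangle$ implies
$\langle\mathcal F(V)\rangle\sim\langle\mathcal F(\wt V)\rangle$.

In the next two proofs the variables are $z_0,z_1,\dots,z_d$. We put
$\varepsilon=z_0-z_1$, and write $\Delta_0$ for the product of all the other
differences $z_a-z_b$, $a<b$.

\begin{lem}\label{head}
Suppose that one of $M,N$ is real, and that one of $\wt M,\wt N$ is real. If
the sequence of pairs $(M,N,Y_2,\dots,Y_d)$ is matched, then so is
$(M\hd N,Y_2,\dots,Y_d)$.
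\end{lem}

\begin{proof}
Let $U=V(M,N,Y_2,\dots,Y_d)$, normalized so that $\rho_{01}=R^{\ren}_{M,N}$.
For an ordering $\sigma$ of $\{1,\dots,d\}$, let $\sigma^+$ and $\sigma^-$ be
obtained by replacing $1$ with $(0,1)$ and with $(1,0)$. Up to a scalar, our
choice of $\rho_{01}$ is characterized by
\[
U_{\sigma^+}\subset U_{\sigma^-},\qquad
U_{\sigma^+}\not\subset\varepsilon U_{\sigma^-}.
\]
These conditions can be read off from the indecomposable summands. By
\ref{remarks} (b), they also hold for $\wt U$.

The module $U^-=U_{\sigma^-}[\Delta_0^{-1}]$ does not depend on $\sigma$.
Define $\mathcal F(U)_\sigma$ to be the image of $U_{\sigma^+}$ in
$U^-/\varepsilon U^-$. By (R2), (R3) and the exactness of $\star$, this image
is the product, in the order $\sigma$, of $(M\hd N)_{z_1}$ and the modules
$(Y_b)_{z_b}$. At $z_0=z_1$, the map which moves $N\star M$ past $Y_b$ is
$R_{N\star M,Y_b}$, up to a scalar and a power of $z_1-z_b$. By naturality it
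restricts to the same multiple of $R_{M\hd N,Y_b}$. Hence the lattices
$\mathcal F(U)_\sigma$ form the configuration $V(M\hd N,Y_2,\dots,Y_d)$, for
some normalization and up to shift.

The same holds for $\wt U$. The construction $\mathcal F$ is additive and uses
only the lattices, so \ref{remarks} (c) applies.
\end{proof}

\begin{lem}\label{cancel}
Let $(X,\wt X)$ be a matched pair of real modules. Let $(S,\wt S)$ be a pair
such that $S$ commutes with $X$ and $\wt S$ commutes with $\wt X$. If
$(X,S\hd X,Y_2,\dots,Y_d)$ is matched, then so is $(S,Y_2,\dots,Y_d)$.
\end{lem}

\begin{proof}
Put $T=S\hd X$, so that $T\simeq S\star X\simeq X\star S$. Let
\[
U=V(X,T,Y_2,\dots,Y_d),\qquad V=V(S,Y_2,\dots,Y_d),
\]
and put $W=X_{z_1}\star V\star X_{z_1}$. We shall recover $W$ from $U$.

Normalize $U$ so that $\rho_{01}$ is the isomorphism $R^{\ren}_{X,T}$. Up to a
scalar, this is equivalent to saying that $U^0=U_\tau[\Delta_0^{-1}]$ does not
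depend on the ordering $\tau$. By \ref{remarks} (b), the same then holds for
$\wt U$. Each $U_\tau/\varepsilon U_\tau$ is a lattice in
$U^0/\varepsilon U^0$.

For an ordering $\sigma$ of $\{1,\dots,d\}$, let $Y_\sigma$ be the product of
the $(Y_b)_{z_b}$, $b\ge2$, in the order induced by $\sigma$. Let $\sigma'$ and
$\sigma''$ be obtained from $\sigma$ by moving $1$ to the first and to the last
place. Omitting the subscript $z_1$, we have the following two lattices in
$U^0/\varepsilon U^0$:
\begin{align*}
U'_\sigma&=T\star Y_\sigma\star X\simeq X\star S\star Y_\sigma\star X
=W_{\sigma'},\\
U''_\sigma&=X\star Y_\sigma\star T\simeq X\star Y_\sigma\star S\star X
=W_{\sigma''}.
\end{align*}

We compare the ways in which $U$ and $W$ identify their localizations.
Consider the $R$-matrices
\begin{align*}
\alpha&:X\star S\star Y_\sigma\star X\to Y_\sigma\star X\star S\star X,\\
\beta&:X\star Y_\sigma\star S\star X\to Y_\sigma\star X\star S\star X .
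\end{align*}
We ignore scalars, and powers of the $z_1-z_b$ which do not depend on $\sigma$.
By (R1), the identification in $W$ is $\beta^{-1}\alpha$. The one in $U$ is
$\beta^{-1}(1\star\eta)\alpha$, where $\eta$ is the automorphism
\[
X\star S\star X\simeq T\star X\xrightarrow{\ r_{T,X}\ }X\star T
\simeq X\star S\star X .
\]
As $X\star S\star X$ is simple, $\eta$ is a scalar. The powers of $z_1-z_b$
can be absorbed in the normalization of $V$. We may therefore identify $W$ with
$U^0/\varepsilon U^0$, up to shift, in such a way that
$W_{\sigma'}=U'_\sigma$ and $W_{\sigma''}=U''_\sigma$ for all $\sigma$.

Let $f'$ be the product of the $z_1-z_b$ over the $b$ which precede $1$ in
$\sigma$, and $f''$ the product over those which follow $1$. Then
$W_\sigma[1/f']=W_{\sigma'}[1/f']$ and
$W_\sigma[1/f'']=W_{\sigma''}[1/f'']$. Since $W_\sigma$ is free and $f',f''$
are coprime, we obtain
\[
W_\sigma=U'_\sigma[1/f']\cap U''_\sigma[1/f''] .
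\]
Thus $W$ is obtained from $U$ by an additive functor, and the same functor
gives $\wt W$ from $\wt U$. By \ref{remarks} (c) and Lemma \ref{pad},
\begin{equation}\label{padded}
[X]\langle V\rangle[X]\sim[\wt X]\langle\wt V\rangle[\wt X].
\end{equation}

It remains to cancel $[X]$. We ignore powers of $v$. Write $[X]=x^h\Xi$ and
$[\wt X]=\wt x^{\,\wt h}\Xi$, with $\Xi\in\Y$ and $h|_J=\wt h|_J$. Write the
two sides of \eqref{padded} as $x^{g+2h}\Psi$ and
$\wt x^{\,\wt g+2\wt h}\Psi$, so that $g|_J=\wt g|_J$. The domain $\T$ is
graded by $\Z^K/y(\Z^J)$, and $\K_d$ is free. Hence
$\langle V\rangle=x^g\Phi$ for some $\Phi\in\K_d\otimes\Y$, and
$\Psi=\Xi^{(g+h)}\Phi^{(h)}\Xi$. This equation determines $\Phi$, and it is the
same for $\wt V$. So $\langle V\rangle\sim\langle\wt V\rangle$.
\end{proof}

We are now in a position to prove (A).

\begin{thm}\label{main}
In the setting of \ref{setting}, let $S\in\C_w$ and $\wt S\in\C_{\wt w}$ be
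simple modules with $g(S)|_J=g(\wt S)|_J$. Then
\[
c_{\bn}(S)=c_{\bn}(\wt S)\qquad\text{for all }\bn\in\N^J .
\]
Moreover, every $\gamma\in\Z^J$ equals $g(S)|_J$ for some $J$-module $S$.
\end{thm}

\begin{proof}
By Proposition \ref{base}, the pairs $(X_j,\wt X_j)$ and $(M_j,\wt M_j)$, for
$j\in J$, form a matched set. It remains matched when we add $(\one,\one)$ and
the pairs $(X_a,\one)$, $(\one,\wt X_a)$ with $a\notin J$. Indeed, such an
$X_a$ commutes with all the modules in question. Adding it to a sequence
amounts to adjoining a variable $z$ and passing to $V\star(X_a)_z$. By Lemma
\ref{pad} this multiplies the class by $x^{e_a}$, which commutes with $\Y$.

Let $\mathcal M$ be a maximal matched set containing these pairs; it exists by
Zorn's lemma. Lemmas \ref{head} and \ref{cancel} can be applied to one entry of
a sequence at a time. Hence $\mathcal M$ has the following two properties.

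(1) If $M,N\in\mathcal M$ and one of the two pairs consists of real modules,
then $M\hd N\in\mathcal M$.

(2) If $X$ and $S$ are as in Lemma \ref{cancel}, and $X$ and $S\hd X$ lie in
$\mathcal M$, then $S\in\mathcal M$.

Apply one sequence of mutations at indices in $J$ to both $t$ and $\wt t$, and
call the resulting seeds $s$ and $\wt s$. They have the same subquiver on $J$.
We claim that for each $j\in J$, the set $\mathcal M$ contains the pair of
their $j$-th cluster variables and the pair of their mutations at $j$. This is
true for $t$ and $\wt t$. Assume it for $s$ and $\wt s$, and mutate at $k$. The
only new pairs are the pairs $(N,\wt N)$ of Lemma \ref{second}, applied to $s$
and $\wt s$. In that lemma $a|_J=\wt a|_J$ and $b|_J=\wt b|_J$. So by (1), the
set $\mathcal M$ contains $(X^a,\wt X^{\wt a})$ and $(X^b,\wt X^{\wt b})$, and
then also $(N\hd X^b,\wt N\hd\wt X^{\wt b})$. By (2) it contains $(N,\wt N)$.
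The claim follows.

In particular, $\mathcal M$ contains pairs $(I_j,\wt I_j)$ with $I_j$ as in
\ref{red}. For $\gamma\in\Z^J$, let $I$ be the cluster monomial in the $I_j$
with exponents $[-\gamma]_+$, and put $S_\gamma=I\hd X^{[\gamma]_+}$. Define
$\wt S_\gamma$ in the same way. Then $(S_\gamma,\wt S_\gamma)\in\mathcal M$ by
(1), and $g(S_\gamma)|_J=\gamma$ by Lemma \ref{gvec} (ii). By \ref{remarks}
(a), $S_\gamma$ and $\wt S_\gamma$ are $J$-modules with the same $g|_J$ and the
same coefficients. This proves the last assertion.

Now let $S$ be any simple module with $g(S)|_J=\gamma$, and put
$h=\sum_{a\notin J}e_a$. By Lemma \ref{gvec} (iii) and \eqref{torus}, for large
$N$ the module $S\hd X^{Nh}$ is a $J$-module with the coefficients
$c_{\bn}(S)$, $\bn\in\N^J$. For large $N$, the vector
$b=g(S)+Nh-g(S_\gamma)$ is also non-negative, and it vanishes on $J$. By Lemma
\ref{gvec} we have $S\hd X^{Nh}\simeq S_\gamma\star X^b$. Hence
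$c_{\bn}(S)=c_{\bn}(S_\gamma)$ for $\bn\in\N^J$. The same argument applies to
$\wt S$, and the theorem follows.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A reduction theorem for decomposition numbers}

\para
Call a quiver $B$ with vertex set $J$ \emph{admissible} if it is a full
subquiver of the quiver of some seed of some $\C_w$. Let $\gamma\in\Z^J$ and
$\bn\in\N^J$. By Theorem \ref{main}, we may define
\[
c^p_B(\gamma,\bn)=c_{\bn}(S),
\]
using any such seed and any simple module $S$ with $g(S)|_J=\gamma$, over a
field of characteristic $p\ge0$. The choice of the field does not matter, since
simple modules are absolutely simple. For a prime $p$ we define
$a^p_B(\gamma,\bn)$ recursively by
\begin{equation}\label{rec}
c^0_B(\gamma,\bn)=\sum_{0\le\bn'\le\bn}
a^p_B(\gamma,\bn')\;c^p_B(\gamma-B\bn',\,\bn-\bn').
\end{equation}

\begin{thm}\label{reduction}
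Let $t$ be any seed of $\C_w$. Let $S$ and $T$ be simple modules of $\C_w$, in
characteristic $0$ and $p$ respectively. Then $a(S,T)=0$ unless
$g(T)=g(S)-y(\bn)$ for some $\bn\in\N^{K^{\ex}}$. In that case
\[
a(S,T)=a^p_{B_J}\bigl(g(S)|_J,\,\bn\bigr)
\]
for every $J\subset K^{\ex}$ which contains the support of $\bn$.
\end{thm}

\begin{proof}
There is no cancellation among the Laurent expansions in \eqref{adj}. So if
$a(S,T)\neq0$, then $g(T)$ is an exponent in $[S]$. This is the first
assertion. For $\bn'\in\N^J$ put $a(\bn')=a(S,T')$ if there is a simple module
$T'$ with $g(T')=g(S)-y(\bn')$, and $a(\bn')=0$ otherwise. Such a module has
$g(T')|_J=g(S)|_J-B_J\bn'$. Comparing the coefficients of
$x^{g(S)-y(\bn'')}$ in \eqref{adj}, for all $\bn''\in\N^J$, shows that the
$a(\bn')$ satisfy the recursion \eqref{rec}.
\end{proof}

The theorem extends to $\C_w^{\mathrm{loc}}$, since frozen factors change
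neither side. Next comes the product formula.

\begin{cor}\label{product}
If an admissible quiver $B$ is the disjoint union of $B_1$ and $B_2$, then
\[
a^p_B\bigl((\gamma_1,\gamma_2),(\bn_1,\bn_2)\bigr)
=a^p_{B_1}(\gamma_1,\bn_1)\;a^p_{B_2}(\gamma_2,\bn_2).
\]
\end{cor}

\begin{proof}
Suppose that $B$ occurs in the seed $t$ for $(\Gamma,w)$. For the graph
$\Gamma\sqcup\Gamma$ and the element $(w,w)$, two copies of $t$ form a seed. We
realize $B$ in it by taking $B_1$ in the first copy and $B_2$ in the second.
The simple modules are now the products of simple modules of the two copies.
So $c^0_B$ and $c^p_B$ factor, and then $a^p_B$ factors by \eqref{rec}.
\end{proof}

\para
Put $v=1$ and invert the frozen variables. The classes of the simple objects of
$\C_w^{\mathrm{loc}}$ in characteristic $p$ form the \emph{dual $p$-canonical
basis} of the resulting cluster algebra $\mathcal A_w$. Consider a
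quasi-isomorphism $\mathcal A_w\to\mathcal A_{\wt w}$ in the sense of Fraser
\cite{F1}, which is also a ring isomorphism. It sends frozen Laurent monomials
to frozen Laurent monomials. For suitable seeds $t$ and $\wt t$, it sends each
$x_k$ to $\wt x_k$ times a frozen Laurent monomial, and each $x^{y_k}$ to
$\wt x^{\,\wt y_k}$.

\begin{cor}\label{auto}
Every such isomorphism carries the dual $p$-canonical basis of $\mathcal A_w$
to that of $\mathcal A_{\wt w}$, for every $p$.
\end{cor}

\begin{proof}
The two seeds have the same quiver; let $J$ be its vertex set. The isomorphism
sends $x^{g(S)}$ to some $\wt x^{\,\wt g}$ with $\wt g|_J=g(S)|_J$. By Theorem
\ref{main}, there is a simple object $\wt S$ of $\C_{\wt w}^{\mathrm{loc}}$
with $g(\wt S)=\wt g$, and it has the same coefficients as $S$. By
\eqref{expansion}, $[S]$ is sent to $[\wt S]$.
\end{proof}

More generally, by Theorem \ref{reduction}, any isomorphism between the quivers
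of two seeds identifies their graded adjustment numbers. For the quivers of
Grassmannians this applies to the cyclic shift and to the braid group action of
\cite{F2}.

We next decide when the numbers $a^p_B$ are trivial. The implication from
finite type was observed by McNamara \cite{Mc}.

\begin{thm}\label{finite}
Let $B$ be admissible and let $p$ be a prime. Then $a^p_B(\gamma,\bn)=0$ for
all $\gamma$ and all $\bn\neq0$ if and only if $B$ has finite cluster type. In
particular, all the simple modules of $\C_w$ remain simple modulo $p$ if and
only if $\mathcal A_w$ has finite type.
\end{thm}

\begin{proof}
Realize $B$ as $B_J$ in a seed $t$. By the proof of Theorem \ref{reduction},
the vanishing means that every $J$-module remains simple modulo $p$. In finite
type, every $\gamma\in\Z^J$ is the $g$-vector of a cluster monomial (see
\cite{Re}). The class of a cluster monomial does not depend on $p$, so
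$c^0_B=c^p_B$, and the vanishing follows.

Suppose that $B$ has infinite type and that the vanishing holds. By
\cite{FZ1}, after mutations in $J$ we find indices $j,k\in J$ with
$m=|b_{jk}|\ge2$. The $\{j,k\}$-modules for this seed are $J$-modules, so the
vanishing holds for the quiver with two vertices and $m$ arrows. This is the
quiver of $\C_u$, where $u=s_1s_2s_1s_2$ and the graph has two vertices joined
by $m$ edges. Hence all the simple modules of $\C_u$ remain simple modulo $p$.

Let $a\ge m$ be a power of $p$, and let $L(i^a)$ be the simple module of the
nil Hecke algebra $R(a\alpha_i)$. Put $L=L(1^a)\hd L(2^a)$, and write $L^0$ or
$L^p$ according to the characteristic. The module $L$ is the only simple module
with the word $1^a2^a$. So $a(L^0,L^p)\ne0$, and \ref{loc} now gives
$[\mathcal Q_uL^0]=[\mathcal Q_uL^p]$. Therefore
$\dim e(\nu)L^0=\dim e(\nu)L^p$ for the $u$-dominated word
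$\nu=1^{a-1}\,2\,1\,2^{a-1}$.

We compute these dimensions. The $\nu$-components of the source and of the
target of $r_{L(1^a),L(2^a)}$ are both copies of $L(1^a)\otimes L(2^a)$. By the
quadratic relation, the map between them is $\pm(\xi-\xi')^m$, where $\xi$ is
the last polynomial generator acting on $L(1^a)$ and $\xi'$ is the first one
acting on $L(2^a)$. As a module over the polynomial generators, $L(i^a)$ is the
coinvariant algebra of $\mathfrak S_a$. So it is free of rank $(a-1)!$ over
$\kk[\xi]/(\xi^a)$. Hence $\dim e(\nu)L$ is $(a-1)!^2$ times the rank of
$(\xi-\xi')^m$ on $\kk[\xi,\xi']/(\xi^a,\xi'^a)$.

In characteristic $p$, the operator $\xi-\xi'$ has $a$ Jordan blocks of size
$a$, so the corank of its $m$-th power is $am$. In characteristic $0$ the
blocks have sizes $1,3,\dots,2a-1$, so the corank is less than $am$, because
$m\ge2$. This is a contradiction.
\end{proof}

\para
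We return to the Ariki-Koike algebra $\mathscr H$, with $p>0$. Let $e$ be the
order of $q^2$. Let $\Gamma$ be a cycle with $e$ vertices (a double edge if
$e=2$), or a long enough path if $e=\infty$. By \cite{BK1,BK2}, $\mathscr H$ is
a quotient of the sum of the $R(\beta)$ with $\beta$ of height $n$. Its graded
Specht modules satisfy
\begin{equation}\label{factor}
[S^\lambda:D']_v=\sum_D\,[S_0^\lambda:D]_v\;a(D,D'),
\end{equation}
where $S_0^\lambda$ and $D$ are the Specht module and the simple modules in
characteristic $0$. The same holds for $\mathfrak S_n$, with $e=p$.

If $e=\infty$, let $w$ be the longest element. If $e<\infty$, let
$w=(s_0s_1\cdots s_{e-1})^n$. This expression is reduced, and every word of
length $n$ is $w$-dominated. Up to reversing all arrows, the initial quiver
then has vertices $1,\dots,e(n-1)$ and arrows
\[
k\to k+e,\qquad k+1\to k,\qquad k+e-1\to k .
\]
In both cases $\mathcal Q_w$ kills no simple module of height $n$. So in each
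seed of $\C_w$ such a module $D$ has a vector $g(D)=g(\mathcal Q_wD)$.
Combining \ref{loc}, Theorem \ref{reduction}, Corollary \ref{product} and
Theorem \ref{finite}, we obtain the following description of the unknown factor
in \eqref{factor}.

\begin{cor}
Fix any seed of $\C_w$, with quiver $B$. Then $a(D,D')=0$ unless
$g(D)-g(D')=y(\bn)$ for some $\bn\ge0$. In that case
\[
a(D,D')=\prod_J a^p_{B_J}\bigl(g(D)|_J,\ \bn|_J\bigr),
\]
where $J$ runs over the connected components of the support of $\bn$. Each
factor depends on $e$, $n$, $r$ and $Q_1,\dots,Q_r$ only through the displayed
arguments. If one of the quivers $B_J$ has finite cluster type, then
$a(D,D')=0$.
\end{cor}

\end{document}
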